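\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}

\title{Sharp finiteness for small dilatation pseudo-Anosovs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Farb, Leininger and Margalit showed that the pseudo-Anosov homeomorphisms with normalized dilatation $\La=\lambda^{|\chi(S)|}$ at most $P$ have only finitely many mapping tori once their singularities are removed. We prove that the number of these manifolds is $P^{\Theta(\log\log P)}$. We also prove that the veering triangulation of a fully punctured mapping torus has at most $\La+\La^{-1}-1$ tetrahedra, and we determine the infinitely many cases of equality. The best previous bound, due to Tsang, was $\La^2/2$.
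\end{abstract}

\section{Introduction}

All surfaces below are connected, oriented and of finite type, with negative Euler characteristic, and their homeomorphisms preserve orientation. The \emph{normalized dilatation} of a pseudo-Anosov $\phi:S\to S$ with dilatation $\lambda(\phi)$ is
\[ \La(\phi)=\lambda(\phi)^{|\chi(S)|}. \]
We call $\phi$ \emph{fully punctured} if its invariant foliations have no singularities other than the punctures. Deleting the singularities turns any pseudo-Anosov into a fully punctured one on a surface $S^\circ$. Let $\Psi_P$ be the set of pseudo-Anosovs, on all surfaces, with $\La(\phi)\le P$. Let $\Psi_P^\circ$ be the set of their fully punctured versions, and $\T(\Psi_P^\circ)$ the set of homeomorphism types of the mapping tori of the latter. The universal finiteness theorem of Farb--Leininger--Margalit \cite{FLM} says that $\T(\Psi_P^\circ)$ is finite.

We determine how complicated these manifolds can be and how many of them there are. The mapping torus of a fully punctured $\phi$ has a canonical ideal triangulation, Agol's \emph{veering triangulation} \cite{Ag}. Let $t(\phi)$ be its number of tetrahedra, and put
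$\mathsf R=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\mathsf L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.

\begin{theorem}\label{T:main}
Every fully punctured pseudo-Anosov $\phi:S\to S$ satisfies
\[ t(\phi)\le \La(\phi)+\La(\phi)^{-1}-1. \]
Equality holds if and only if $S$ is the once-punctured torus and $\phi$ is conjugate to $\pm\mathsf R^k\mathsf L$ or $\pm\mathsf R\mathsf L^k$ for some $k\ge1$.
\end{theorem}

\begin{theorem}\label{T:count}
There are constants $C_2>C_1>0$ such that, for all sufficiently large $P$,
\[ P^{\,C_1\log\log P}\le|\T(\Psi_P^\circ)|\le P^{\,C_2\log\log P}. \]
\end{theorem}

\subsection{Earlier bounds}

Agol introduced veering triangulations in \cite{Ag} and used them to make the finiteness theorem effective. His estimate was corrected by Agol--Tsang \cite{AT}, who obtained $t=O(\La^6\log\La)$. Tsang \cite{Ts} improved this to $t\le\La^2/2$, which is the best earlier bound that we know of. Theorem~\ref{T:main} replaces it with a linear bound that is attained for every value $t\ge2$.

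Counting all gluings of the number of tetrahedra allowed by \cite{Ts} gives $|\T(\Psi_P^\circ)|\le\exp(O(P^6\log P))$. Theorem~\ref{T:count} gives the true order of magnitude of the logarithm. In particular, no polynomial bound holds.

\subsection{Toggles}

The tetrahedra of a veering triangulation are of two kinds, \emph{toggles} and \emph{fans}; see Section~\ref{S:veering}. The count in Theorem~\ref{T:count} is small because there are few toggles. Let $\mu=(1+\sqrt5)/2$.

\begin{theorem}\label{T:toggle}
If the veering triangulation of a fully punctured pseudo-Anosov $\phi$ has $m$ toggles, then $\La(\phi)\ge\mu^m$.
\end{theorem}

Equality holds for $(\mathsf{RL})^k$. One may compare this with the theorem of Kojima--McShane \cite{KM} that the volume of the mapping torus is at most $3\pi\log\La$.

\subsection{Dehn filling and minimizers}

The Euler--Poincar\'e formula gives $|\chi(S^\circ)|\le3|\chi(S)|$, so elements of $\Psi_P^\circ$ have $\La\le P^3$. Also, the least dilatation $\delta_g$ on the closed surface of genus $g\geq 2$ satisfies $\delta_g^{2g-2}\le(2+\sqrt3)^2$ by \cite{HK,Mi}. Hence Theorem~\ref{T:main} has the following consequence.

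\begin{corollary}
The mapping torus of any element of $\Psi_P$ is a Dehn filling of a fibered hyperbolic $3$--manifold made of at most $P^3+P^{-3}-1$ ideal tetrahedra. For a map realizing $\delta_g$, at most $2701$ tetrahedra are needed.
\end{corollary}

The quadratic bound allows more than three million tetrahedra here. For another comparison, the computer search in \cite{Ts} for maps with $\La\le\mu^4$ runs through triangulations with up to $16$ tetrahedra. By Theorem~\ref{T:main}, six suffice.

Theorem~\ref{T:main} is optimal when $\La$ is measured on the fully punctured surface. We do not claim that the passage from $P$ to $P^3$ is optimal.

\begin{question}
What is the growth rate of $\max\{t(\phi):\phi\in\Psi_P^\circ\}$? Does the quotient $\log|\T(\Psi_P^\circ)|/(\log P\log\log P)$ converge?
\end{question}

\subsection{Outline of the proof}

We use Gu\'eritaud's description of the triangulation by rectangles \cite{Gu}. Our starting point is Tsang's idea \cite{Ts} of adding up widths along circuits of the dual graph whose total height is fixed by $\chi(S)$. He uses Eulerian circuits. We use all the branch cycles at once, and cut them into pieces called runs, which are closely related to his hooks.

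\medskip
\emph{Step 1:} Each tetrahedron contributes two reciprocal increments to the runs [Section~\ref{S:veering}]. A product inequality then bounds the runs in terms of $\La$ and gives Theorem~\ref{T:toggle} [Proposition~\ref{P:product}].

\smallskip
\emph{Step 2:} The same inequality gives Theorem~\ref{T:main} unless a single run contains at least half of all the oriented edges [Proposition~\ref{P:reduce}].

\smallskip
\emph{Step 3:} Such a run overlaps a translate of itself, so that its increments form geometric progressions [Section~\ref{S:shift}].

\smallskip
\emph{Step 4:} These progressions force $\La$ to be too large. We argue separately when there are several edges of the opposite color [Section~\ref{S:several}] and when there is only one [Section~\ref{S:one}].

\smallskip
\emph{Step 5:} The triangulation is encoded by $O(m)$ integers of controlled product. This gives the upper bound in Theorem~\ref{T:count}, and finite covers give the lower bound [Section~\ref{S:count}].

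\section{Veering triangulations and runs}\label{S:veering}

Until Section~\ref{S:count} we fix a fully punctured $\phi:S\to S$, and write $\lambda$, $\La$, $t$ for its invariants.

\subsection{Rectangles}

Give $S$ the flat metric in which the invariant foliations are horizontal and vertical. Complete the universal cover, and call the added points \emph{vertices}. No horizontal or vertical segment joins two vertices. The fundamental group $\Gamma$ of the mapping torus acts by the lifts of powers of $\phi$. Each element multiplies widths by a power of $\lambda$ and divides heights by the same number. Objects in the same $\Gamma$--orbit are \emph{equivalent}, written $\sim$. Edges, tetrahedra and so on are always counted up to equivalence.

A \emph{rectangle} has horizontal and vertical sides and no vertex in its interior. A maximal rectangle has a vertex in each side. By \cite[Theorem 1.1]{Gu}, the maximal rectangles are the tetrahedra of the lifted veering triangulation. Its edges are the segments between two vertices that are diagonals of rectangles.

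An edge is \emph{red} if its slope is positive and \emph{blue} otherwise. Reversing the orientation of $S$ exchanges the colors, while rotating a picture by $\pi$ preserves them. In a tetrahedron, the \emph{wide edge} joins the left and right vertices and the \emph{tall edge} joins the other two. Each edge is the wide edge of one tetrahedron and the tall edge of one tetrahedron, so there are $t$ edges. A tetrahedron is a \emph{fan} if its wide and tall edges have the same color, and a \emph{toggle} otherwise. We write $f$ and $m$ for the numbers of fans and toggles, so that $t=f+m$.

\subsection{Darts and prongs}

A \emph{dart} is an oriented edge $p=(V,V')$. We write $\bar p=(V',V)$ for its reverse and $w(p)$ for its width. An element of $\Gamma$ preserving an edge preserves its width and fixes its midpoint, so it is trivial. In particular $p\not\sim\bar p$.

A \emph{prong} is a horizontal ray from a vertex. A dart lies \emph{on} the prong that bounds the quadrant in which it starts. Every quadrant contains a dart, as one sees by widening a thin rectangle until it meets a vertex. The darts on a prong have distinct widths, and we order them by width.

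If the image of a prong in $S$ has period $k$ under $\phi$, then its stabilizer is generated by an element that multiplies widths by $\lambda^k$. We call $\lambda^k$ the \emph{period} of the prong. Thus the darts on a prong form a periodic bi-infinite sequence containing both colors. The prongs at a vertex are ordered like $\Z$, and the stabilizer of the vertex acts on them by translations, so they all have the same period. Since $S$ has $2|\chi(S)|$ prongs,
\begin{equation}\label{E:periods}
\text{the product of the periods of the classes of prongs is }\La^2 .
\end{equation}

Let $p'$ be the predecessor of $p$ on its prong, and let $p''$ be the last dart before $p$ whose color differs from that of $p'$. Let $p^+=\sigma(p)$ be the first dart after $p$ of the same color as $p$, and put $\tau(p)=\overline{\sigma(\bar p)}$.

\begin{lemma}\label{L:tet}
Let $T$ be a maximal rectangle with left, right, upper and bottom vertices $L,R,U,B$, and let $p=(L,R)$.
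\begin{enumerate}
\item The last red dart before $p$ is $(L,U)$, and the last blue one is $(L,B)$. The dart $p'$ has the color of the tall edge.
\item If the tall edge is red, then $(B,U)^+=(B,R)$ and $(U,B)^+=(U,L)$. If it is blue, then $(U,B)^+=(U,R)$ and $(B,U)^+=(B,L)$.
\item The number $r(p)=(w(p)-w(p'))/w(p'')$ equals $w(\bar p'')/w(p'')$. Hence $r(p)r(\bar p)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A red dart between $(L,U)$ and $p$ would have to end lower than $U$, since otherwise its rectangle would contain $U$. It would then end in the interior of $T$, which is impossible. The same argument applies to $(L,B)$ and to the pairs in (2). Moreover $(L,U)$ is wider than $(L,B)$ exactly when $BU$ is red. In that case $w(p)-w(p')=w(R,U)$, and $\bar p''=(R,U)$ by (1) applied to the rotated picture. The blue case is symmetric.
\end{proof}

\begin{lemma}\label{L:connected}
Suppose that a nonempty set of prongs contains the prong of $\bar p$ whenever it contains the prong of $p$. Then it contains every prong.
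\end{lemma}

\begin{proof}
Mark the tetrahedra whose wide edges lie on these prongs. A face belongs to two tetrahedra, obtained by extending its bounding rectangle horizontally and vertically. In the first, labeled as above, the face is $LBU$ or $RBU$. Its widest edge is therefore given by $p'$ or $\bar p'$, and this is the wide edge of the second. So adjacent tetrahedra are both marked or both unmarked, and all are marked.
\end{proof}

\subsection{Runs}

A \emph{run} is a maximal string $p_1,\dots,p_a$ of consecutive darts of one color. These darts are pairwise inequivalent. The preceding dart $p_0$ is the \emph{base} of the run, and we denote the following dart by $p_{a+1}$. Put $n=a-1$ and
\[ x_j=\frac{w(p_j)}{w(p_0)},\qquad r_j=x_{j+1}-x_j=r(p_{j+1})\quad(1\le j\le a), \]
\[ u=x_1,\qquad E=x_a,\qquad D=x_{a+1},\qquad d=E-u=r_1+\dots+r_n . \]
The tetrahedron $T_j$ with wide edge $p_{j+1}$ is a fan for $1\le j\le n$ and a toggle for $j=a$. Hence there are $2m$ runs, $m$ of each color. Each fan contributes two reciprocal terms to the sums $d$, so
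\begin{equation}\label{E:sum}
\sum_{\rm runs}d\ge2f .
\end{equation}
An index $j\le n$ is \emph{self-paired}, with \emph{partner} $k\le n$, if $\bar p_{j+1}\sim p_{k+1}$.

For a red run we write $p_0=(L,B)$ and $p_j=(L,U_j)$, and we scale so that $w(p_0)=1$. By Lemma~\ref{L:tet}(1), the left, right, upper and bottom vertices of $T_j$ are $L,U_{j+1},U_j,B$. The next lemma has a mirror image for blue runs.

\begin{lemma}\label{L:run}
For a red run and $1\le j\le a$ the following hold.
\begin{enumerate}
\item $\sigma(B,U_j)=(B,U_{j+1})$ and $\tau(B,U_j)=(L,U_j)$.
\item The dart $(U_{j+1},U_j)$ has width $r_j$ and is the base of a red run. That run contains $\bar p_{j+1}$ if $j\le n$, and is followed by $\bar p_{j+1}$ if $j=a$. So $j\le n$ is self-paired exactly when $(U_{j+1},U_j)\sim p_0$.
\item If $j$ is self-paired with partner $k$, then $j\ne k$ and $r_j=x_{j+1}/x_{k+1}=1/r_k$. If also $r_j\ge1$, then $x_{j+1}\ge4$.
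\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) are Lemma~\ref{L:tet} for $T_j$. In (3), we have $j\neq k$ because no dart is equivalent to its reverse, and $x_{k+1}=x_{j+1}/r_j$ by (2). If $r_j\ge1$ then $k<j$, so $x_{j+1}/r_j\le x_j=x_{j+1}-r_j$. Thus $x_{j+1}\ge r_j^2/(r_j-1)\ge4$.
\end{proof}

The run with base $(U_{a+1},U_a)$ is the \emph{mate} of the given run. The darts following the two runs are reverse to each other, so mating is an involution without fixed points on the runs of each color. In particular $m$ is even. The value of $D$ for the mate is
\begin{equation}\label{E:mate}
D^*=\frac{D}{r_a}=\frac D{D-E},\qquad\text{and so}\qquad DD^*\ge4E>4 .
\end{equation}

\section{The product inequality}

Define $\beta\ge1$ by $\beta^2=\prod_{\rm runs}(1+d)$, and put $\alpha=\La+\La^{-1}-\beta$.

\begin{proposition}\label{P:product}
We have $\beta^{1/m}\le\La^{1/m}-\La^{-1/m}$, with equality only if $(u-1)/(1+d)$ is the same for all runs. Consequently $\alpha\ge2$ if $m=2$, $\alpha\ge2+4\sqrt\beta$ if $m=4$, and $\alpha\ge3m-1$ if $m\ge6$. In all cases $\alpha\ge2m-2$.
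\end{proposition}

\begin{proof}
The last dart of a run is the base of the next, so $\prod E=\La^2$ by \eqref{E:periods}. The value of $u-1$ for the next run is $r_a/E$. The numbers $r_a$ of mates are reciprocal, so $\prod(u-1)=\La^{-2}$. Now $E=(1+d)+(u-1)$, and the geometric mean is superadditive, with equality only for proportional vectors. Taking geometric means over the $2m$ runs gives the first assertion.

Define the Lucas polynomials by $F_0=2$, $F_1=Y$ and $F_{k+1}=YF_k+F_{k-1}$. For $k\geq1$ they are monic with nonnegative coefficients, and $F_m(X-X^{-1})=X^m+X^{-m}$ for even $m$. Hence $\La+\La^{-1}\ge F_m(\beta^{1/m})$. Finally, $F_2=Y^2+2$, $F_4=Y^4+4Y^2+2$, and $F_m(1)\ge3m$ for $m\ge6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:toggle}]
Since $\beta\ge1$, we have $\La^{1/m}-\La^{-1/m}\ge1$.
\end{proof}

From here to the end of Section~\ref{S:one} we assume that
\begin{equation}\label{E:assume}
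\La+\La^{-1}\le t+1,\qquad\text{that is,}\qquad \alpha+\beta\le f+m+1 .
\end{equation}
Choose a run for which $d$ is largest. Unless we say otherwise, the symbols $a,n,x_j,r_j,u,E,D,d$ now refer to this run. Let $s$, $y$ and $z$ be the numbers of fans that contribute two, one and no terms to $d$. Then
\[ n=2s+y,\qquad f=s+y+z . \]
We call the run \emph{long} if $d>f$ and $a\ge t$. The condition $a\ge t$ says that $s-z\ge m-1$. So a long run has $s>z$, and in particular it has a self-paired index.

\begin{proposition}\label{P:reduce}
Under \eqref{E:assume}, either the chosen run is long, or $S$ is the once-punctured torus and $m=2$.
\end{proposition}

\begin{proof}
First suppose that $d>f$. Let $g$ be the sum of the values of $d$ for the other runs. Then $d\ge2s+\sum r_j$ and $g\ge2z+\sum r_j^{-1}$, where both sums are over the $y$ indices that are not self-paired. We claim that
\[ \beta>f+1-\max(s-z,0). \]
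We have $\beta^2\ge(1+d)(1+g)$, so the claim is clear if $g\ge d$. If $g<d$, then $\beta>1+\sqrt{dg}$. When $s\ge z$, Cauchy--Schwarz gives $\sqrt{dg}\ge y+2z=f-(s-z)$. When $s<z$, put $\omega=\sqrt{d/g}>1$, and note that
\[ 2\sqrt{dg}=d/\omega+\omega g\ge2y+2s/\omega+2z\omega\ge2f . \]
This proves the claim. By \eqref{E:assume} we get $\max(s-z,0)>\alpha-m\ge m-2$, so the run is long.

Now suppose that $d\le f$. By \eqref{E:sum} and the concavity of $\log(1+x)$ on $[0,f]$, we have $\beta\ge f+1$. So \eqref{E:assume} forces $m=\alpha=2$ and $\beta=f+1$. If $f>0$, then equality implies that $r=1$ on the wide darts of all fans, that two runs have $d=f$, and that the other two have $d=0$. No index is self-paired, by Lemma~\ref{L:run}(3), so the first two runs share their fans and have the same color.

Thus, for any $f\geq0$, the two runs of each color have equal $d$. By the case of equality in Proposition~\ref{P:product}, they also have equal $u$ and equal $E$. It follows that mates have equal $r_a$, and so $r(p)=1$ for every dart. It also follows that on each prong the widths of the last darts of the red runs form a geometric progression of ratio $\La$. The same is true for blue, and each of the two progressions determines the other.

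Since $w(p'')=w(\bar p'')$, the prongs of $p$ and $\bar p$ carry the same progressions. By Lemma~\ref{L:connected} all prongs do. These progressions are therefore invariant under multiplication by $\lambda$. So $\lambda$ is a power of $\La$, and $|\chi(S)|=1$. The thrice-punctured sphere has no pseudo-Anosovs, so $S$ is the once-punctured torus.
\end{proof}

The following is proved in the next three sections.

\begin{theorem}\label{T:nolong}
Under \eqref{E:assume}, the chosen run is not long.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}, given Theorem~\ref{T:nolong}]
On the once-punctured torus, $\pm\phi$ is conjugate to a positive word in $\mathsf R$ and $\mathsf L$, whose trace is $\La+\La^{-1}$. The veering triangulation is the monodromy triangulation of \cite{FH}. It has a tetrahedron for each letter, and a toggle for each cyclic change of letter. So \eqref{E:assume} can hold only for the maps $\pm\mathsf R^k\mathsf L^l$. For these,
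\[ \La+\La^{-1}-1-t=(kl+2)-1-(k+l)=(k-1)(l-1). \qedhere \]
\end{proof}

\section{Long runs I: self-similarity}\label{S:shift}

Suppose for a contradiction that the chosen run is long. We may take it to be red, with base $c=(L,B)$ of width $1$.

\subsection{The shift}

Number the red darts on the prong of $c$ by $\Z$ so that $(L,U_i)$ has number $i$ for $1\le i\le a$. Let $\xi_i$ be the width of dart number $i$, and let $J$ be the number of classes of these darts. So $\xi_i=x_i$ for $1\le i\le a$.

\begin{lemma}\label{L:shift}
There are positive integers $N_\pm$ with $N_++N_-=J$, and an element $h\in\Gamma$ taking $(B,U_i)$ to dart number $i-N_+$ for $1\le i\le a+1$. There are $\theta_\pm>0$, whose product is the period of the prong of $c$, such that
\begin{equation}\label{E:shift}
x_i=1+\theta_+\xi_{i-N_+},\qquad \xi_{i+N_-}=\theta_-(x_i-1)\qquad(1\le i\le a+1).
\end{equation}
\end{lemma}

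\begin{proof}
The darts $(L,U_i)$ with $i\le a$ are pairwise inequivalent. By Lemma~\ref{L:run}(1), so are the darts $(B,U_i)$ with $i\le a$. There are at most $2t-2<2a$ classes of red darts, so some $h$ takes a dart of the second list to one of the first. The $(B,U_i)$ are consecutive red darts, so $h$ shifts all their numbers by the same amount.

Composing with the stabilizer of the prong of $c$ changes this amount by any multiple of $J$. It cannot be made zero, since then $h$ would fix the edge $U_1U_2$ while taking $B$ to $L$. Choose the shifts $-N_+$ and $N_-$, and compare widths.
\end{proof}

\begin{lemma}\label{L:descent}
There are partners $k<j$ with $j\le N_+$.
\end{lemma}

\begin{proof}
Choose partners $k<j$ with least sum, and suppose that $j>N=N_+$. Then $h$ takes $(U_{j+1},U_j)$ to $(U_{j+1-N},U_{j-N})$, so $j-N$ is self-paired. It also takes $(U_{j+1},B)$, the predecessor of $(U_{j+1},L)$, to $(U_{j+1-N},L)$. So the partner of $j-N$ is $k-1$, contradicting minimality.
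\end{proof}

\subsection{Blue darts}

For a blue dart $p$, put $D(p)=w(p^+)/w(p)$. Let $u(p)\le D(p)$ be the ratio of the width of the successor of $p$ to $w(p)$. When $p$ is the base of a run these are the $D$ and $u$ of that run. By \eqref{E:periods}, the product of $D(p)$ over the blue classes is $\La^2$. We write $\bar D=D(\bar c)$ and $\bar u=u(\bar c)$.

\begin{lemma}\label{L:blue}
Every blue dart $p$ satisfies
\[ u\big(\overline{p^+}\big)=\frac{D(p)+D(\bar p)-1}{D(p)}. \]
If $D>\La$, then $\bar c^{\,+}\sim c$, and hence $\bar u=(D+\bar D-1)/\bar D$.
\end{lemma}

\begin{proof}
Take the tetrahedron with tall edge $p$. By Lemma~\ref{L:tet}, its wide edge has width $w(p^+)+w(\bar p^{\,+})-w(p)$, and one of its darts is the successor of $\overline{p^+}$. This gives the formula.

Let $q$ be the reverse of $\bar c^{\,+}$, so that $\bar D\,D(q)\ge \bar D\,u(q)>D$. If $q$ is equivalent to neither $c$ nor $\bar c$, then $\La^2\ge D\bar D\,D(q)>D^2$. If $q\sim c$, then $\bar c^{\,+}\sim\bar c$, and the prongs at $B$ have period $\bar D$. So do those at $L=hB$. Hence $D\le\bar D$, and $\La^2\ge D\bar D\ge D^2$. Thus $D>\La$ forces $q\sim\bar c$.
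\end{proof}

\section{Long runs II: several blue edges}\label{S:several}

In this section we prove Theorem~\ref{T:nolong} when there are at least two blue edges.

\subsection{The long run dominates}

\begin{lemma}\label{L:big}
We have $E>\La-1$ and $D>\La$.
\end{lemma}

\begin{proof}
Suppose that $E\le\La-1$. Then $1+d<E<t$, so $0<d-f<m-1$. By \eqref{E:sum},
\[ \beta^2\ge(1+d)(1+2f-d)=(f+1)^2-(d-f)^2 . \]
Hence $\beta>f+2-m$, and $\alpha<2m-1$ by \eqref{E:assume}. Since $\beta^2\ge1+d>3$, Proposition~\ref{P:product} leaves only $m=2$.

So $d<f+1$, and there are $f_1\ge1$ fans with a blue wide edge. Let $d_1$ be the value of $d$ for the other red run. If $d_1<1/2$, then $r_j>2$ for each $j\le n$ that is not self-paired. This gives $d\ge2s+2y\ge f+1$, which is false. So $d_1\ge1/2$. Using $d+d_1\ge2(f-f_1)$, we get
\[ \frac{\beta^2}{1+d}\ge(1+d_1)(1+2f_1)\ge2+d_1+2f_1\ge2+2f-d>f+1 . \]
Thus $\beta>f+1$, contrary to \eqref{E:assume}. This proves that $E>\La-1$.

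If $r_a\ge1$, it follows that $D=E+r_a>\La$. If $r_a<1$, then \eqref{E:mate} would give $\La\ge\sqrt{DD^*}=(E+r_a)/\sqrt{r_a}\ge E+1$, which we have just excluded.
\end{proof}

By Lemma~\ref{L:blue} we now have $\bar c^{\,+}\sim c$ and $\bar D^2\ge\bar D\bar u>D$.

\begin{lemma}
The dart $c^+$ is equivalent to neither $c$ nor $\bar c$.
\end{lemma}

\begin{proof}
Since $\bar c^{\,+}\sim c$, we have $c^+\not\sim c$. Suppose that $c^+\sim\bar c$. Then $c$ and $\bar c$ are the only blue classes on the prong of $c$. The prongs of $\bar c$ and $(B,U_1)$ are adjacent at $B$, and both are equivalent to the prong of $c$. Hence so is every prong at $B$ or at $L=hB$.

Let $\Omega$ be the set of red classes on the prong of $c$. By Lemma~\ref{L:run}(1), $\tau^{-1}$ sends them to darts starting at vertices equivalent to $B$ or $L$. So $\tau\Omega=\Omega$. The set $\bar\Omega$ of reverses is a single cycle of $\tau$, and it meets $\Omega$ because there is a self-paired index. Thus $\bar\Omega=\Omega$. By Lemma~\ref{L:connected} all prongs are equivalent, so there is only one blue edge, a contradiction.
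\end{proof}

Define blue darts $c_1,c_2$ by $c_1^+=\overline{c^+}$ and $c_2^+=\bar c$, and put $D_i=D(c_i)$. The darts $c^+,c,\overline{c^+},\bar c$ are pairwise inequivalent. Applying $\sigma^{-1}$, so are $c,\bar c,c_1,c_2$. The dart $c_1$ is the base of the mate of the long run, so $D_1=D/(D-E)$. If $\bar c$ is the base of a run, then $c_2$ is the base of its mate, up to equivalence.

Let $Q=\La^2/(D\bar D)$. This is the product of $D(p)$ over the blue classes other than $c$ and $\bar c$, so $Q\ge D_1$. Lemma~\ref{L:blue} with $p=c_2$ gives $u<D(\bar c_2)\le Q$. Also $Q<D/\bar D<\sqrt D$, whence $D-E\ge D/Q>Q$. In summary,
\begin{equation}\label{E:Q}
u<Q,\qquad E+Q<D,\qquad E\le(1-1/Q)D,\qquad D^{3/2}Q<\La^2 .
\end{equation}

If $\bar c$ is not the base of a run, then the tetrahedron with wide edge $c$ is a fan, which we call \emph{exceptional}. Let $g$ be the sum of all terms that the nonexceptional fans contribute to the values of $d$ of the runs other than the long one.

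\begin{lemma}\label{L:numbers}
We have $\La>100$, $\ 2m<0.04\La$, $\ E>1.55\La$ and $Eg\le\La^2/16$.
\end{lemma}

\begin{proof}
Put $K=\min(16,\bar u)$ and $k=m/2$. We first show that
\begin{equation}\label{E:two}
Eg\le\La^2/K\qquad\text{and}\qquad\La^2\ge2^{k-1}D^{3/2}D_1 .
\end{equation}
We use the inequality $\sum(e_i-1)\le\prod e_i-1$ for $e_i\ge1$, and the fact that the values of $E$ have product $\La^2$.

Suppose that $\bar c$ is not a base, and let $E_0$ be the value of $E$ for the blue run ending at $c$. That run contributes at most $E_0/\bar u-1$ to $g$, so $g\le\La^2/(E\bar u)$. Applying \eqref{E:mate} to the other $k-1$ pairs of red mates gives $\La^2\ge4^{k-1}DD_1\bar D$, and $\bar D>\sqrt D$.

Suppose instead that $\bar c$ is a base, and let $\bar E\ge\bar u$ be the value of $E$ for its run. Then $k\ge2$, and $\La^2\ge16E\bar E$ by \eqref{E:mate}. So $K\le\bar E\le\La^2/(KE)$, and
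\[ g\le\bar E-\bar u+\frac{\La^2}{E\bar E}\le K-\bar u+\frac{\La^2}{KE}\le\frac{\La^2}{KE}. \]
Moreover $(\bar DD_2)^2\ge4\bar E\bar D>4D$ and $\La^2\ge4^{k-2}DD_1\bar DD_2$. This proves \eqref{E:two}.

Minimizing over $D>E$ gives $D^{5/2}/(D-E)\ge5.37E^{3/2}$ and $D^3/(D-E)\ge6.75E^2$. Since $\bar u>D/\bar D=D^2Q/\La^2$, we obtain
\begin{equation}\label{E:boot}
\La^2\ge5.37\cdot2^{k-1}E^{3/2},\qquad \bar u>6.75\,E^2/\La^2 .
\end{equation}
As $E>\La-1$ and $\La\ge\mu^2$, the first inequality forces $\La>25$. So $E>0.96\La$, and \eqref{E:boot} gives $\La>25k$ and $K>6.2$. Hence $2m<0.16\La$ and $g<0.17\La$.

The nonexceptional fans give $2(f-1)\le d+g<E-1+g$, and $f>\La-1-m$. Therefore
\[ E>2\La-3-2m-g>1.55\La . \]
A second use of \eqref{E:boot} gives $\La>100k$ and $K=16$.
\end{proof}

\subsection{The long run is too short}

Let $N$ be the smaller of $N_\pm$, and let $\theta$ be the corresponding $\theta_\pm$. There are at most $t-2$ red edges, so $N\le t-2<n$. Put
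\[ X=\sum_{j\le n}r_j^{-1},\qquad \nu=\min(n/2,\,n-N). \]

\begin{lemma}\label{L:nu}
We have $\nu^2\le X\sqrt{2QD}$.
\end{lemma}

\begin{proof}
If $N=N_+$, then Lemma~\ref{L:descent} and \eqref{E:shift} give $2<x_{N+1}-x_1=1+(\theta-1)u$. So $\theta>1$, and $A=1/(\theta-1)$ is less than $u$. Otherwise $\theta=x_{N+1}/(x_1-1)>1$, and we put $A=-\theta/(\theta-1)$. In both cases
\[ x_{i+N}+A=\theta(x_i+A)\qquad(1\le i\le a-N). \]
Since $x_{N+1}>x_1$, the number $v=u+A$ is positive. By \eqref{E:Q}, $v<2Q$ and $E+A<D$.

For $0\le j\le n$ let $\Phi(j)=(x_{j+1}+A)/v$. Then $\Phi(j+N)=\Phi(j)\Phi(N)$ whenever $j+N\le n$. By Cauchy--Schwarz, $\Phi(j)\ge1+j^2/(vX)$. Since $v^2\Phi(n)<2QD$, it suffices to prove that $\Phi(n)\ge\nu^4/(vX)^2$. If $N\ge n/2$, this follows from $\Phi(n)=\Phi(N)\Phi(n-N)$.

If $N<n/2$, let $n_1$ be the largest multiple of $N$ not exceeding $n/2$, and put $n_2=N$ and $n_3=n-n_1-n_2$. All three lie in $[0,n/2]$, and $\Phi(n)=\prod\Phi(n_i)$. So we must show that $\prod(1+b_i^2)\ge b^4$ whenever $b_1,b_2,b_3\in[0,b]$ have sum $2b$. We may assume that $b\ge1$. Put $e=b_1b_2b_3/b$. The inequality $\prod(b-b_i)\ge0$ says that $\sum_{i<j}b_ib_j\ge b^2+e$. Hence
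\begin{align*}
\prod(1+b_i^2)&=\Big(\sum_{i<j}b_ib_j-1\Big)^2+(2b-b_1b_2b_3)^2\\
&\ge(b^2+e-1)^2+b^2(2-e)^2=b^4+b^2+(1+b^2)(e-1)^2.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:nolong} when there are several blue edges]
As $N\le t-2$ and $n\le2f\le2t-4$, we have $\nu\ge n-t+2$. Also $2t=n+y+2z+2m$ and $2(z-1)\le g$. Hence
\[ t\le\nu+y+g+2m . \]
Let $d_0$ be the sum of the $r_j$ over the $y$ indices that are not self-paired. Then $y^2\le d_0g$, and $X+d_0\le d+g<1.03E$ by Lemma~\ref{L:numbers}. By \eqref{E:Q},
\[ E\sqrt{2QD}\le(1-1/Q)\sqrt{2/Q}\,\La^2<0.545\La^2, \]
since the function of $Q$ is largest at $Q=3$. Lemma~\ref{L:nu} and Cauchy--Schwarz now give
\[ (\nu+y)^2\le(X+d_0)\big(\sqrt{2QD}+g\big)\le1.03\,(0.545+0.0625)\La^2<0.64\La^2 . \]
Since $g<0.05\La$, we get $t<(0.8+0.05+0.04)\La<\La-1$, contradicting \eqref{E:assume}.
\end{proof}

\section{Long runs III: one blue edge}\label{S:one}

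It remains to treat the case where $c$ and $\bar c$ are the only blue classes. Then $m=2$ and $t=f+2$. There are two red runs, with bases $c$ and $\bar c$, and they are mates. We put bars on the quantities of the second run. Thus $n+\bar n=2f$ and $\La^2=D\bar D$. By \eqref{E:mate}, the number $\kappa=D/\bar D$ equals $r_a$.

\subsection{Exact relations}

If $c^+\sim c$, then the prongs at $L$ and at $B$ have periods $D$ and $\bar D$, and so $D=\bar D$ by Lemma~\ref{L:shift}. Otherwise $c^+\sim\bar c$. In both cases Lemma~\ref{L:blue} gives
\begin{equation}\label{E:u}
u=1+\kappa^{-1}-D^{-1},\qquad \bar u=1+\kappa-\bar D^{-1}=\kappa u .
\end{equation}
Since $D=u+d+\kappa$ and $\bar D=\bar u+\bar d+\kappa^{-1}$, we obtain
\begin{equation}\label{E:trace}
D+D^{-1}=d+1+\kappa+\kappa^{-1},\qquad \bar D+\bar D^{-1}=\bar d+1+\kappa+\kappa^{-1}.
\end{equation}
In particular $\bar D>1+\kappa$, and $\kappa\ge1$ because $d\ge\bar d$. If $\kappa=1$, then $\La+\La^{-1}=d+3>t+1$. So $\kappa>1$ and $c^+\sim\bar c$. All prongs are therefore equivalent, with period $D\bar D$, and $J=2f+2$.

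\begin{lemma}\label{L:area}
Let $(L,V)$ be red dart number $0$. Then $(U_1,V)\sim\bar c$, $\ \xi_0=1-1/D$, and $\sum_{j\le n}r_j^{-1}=d$. The corresponding statements hold for the second run.
\end{lemma}

\begin{proof}
Scale so that $c$ also has height $1$. All blue edges are equivalent, so each has height reciprocal to its width. The tetrahedron with wide edge $LU_1$ has the blue tall edge $VB$. By Lemma~\ref{L:tet}(2), $(B,V)^+=\bar c$ and $(V,B)^+=(V,U_1)$. Hence $(B,V)\sim c$ has width $1/D$, and $(V,U_1)\sim c$. This proves the first two claims. By \eqref{E:u}, the edge $VU_1$ has width $1/\kappa$.

Measure heights from $B$. Then $V$ is at height $D$, and $U_1$ is at height $D-\kappa=E$. The vertex $U_{a+1}$ is at height $1-1/D$, and $U_a$ is at height $1-1/D+1/\kappa=u$. The edges $U_jU_{j+1}$ with $j\le n$ have heights $1/r_j$, and these add up to $E-u=d$. The argument is symmetric in $c$ and $\bar c$.
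\end{proof}

It follows that $\bar d\ge\bar n$, and that
\[ \Delta:=d-n=\sum_{j\le n}\big(\cosh(\log r_j)-1\big). \]
Put $\omega=\sqrt\kappa$, $\ \eta=\omega-1>0$ and $H=\omega^2+2\omega+5$.

\begin{lemma}\label{L:F}
We have $\Delta+\eta^2(\bar n+H)<\eta(n-\bar n)$.
\end{lemma}

\begin{proof}
Add $\kappa$ times the second equation of \eqref{E:trace} to the first. As $D=\La\omega$ and $\bar D=\La/\omega$, the result is
\[ 2\omega(\La+\La^{-1})+\frac{(\kappa-1)^2}{D}=d+\kappa\bar d+(1+\kappa)(1+\kappa+\kappa^{-1}). \]
The last term equals $6\omega+\eta^2(H+2/\omega+1/\kappa)$. By \eqref{E:assume}, $2(\La+\La^{-1})\le n+\bar n+6$. Substituting $d=n+\Delta$ and $\bar d\ge\bar n$, we get
\[ \Delta+\eta^2\Big(\bar n+H+\frac2\omega+\frac1\kappa-\frac{(\omega+1)^2}{D}\Big)\le\eta(n-\bar n). \]
Finally $D>\kappa(1+\kappa)$, so $(\omega+1)^2/D<2/\kappa<2/\omega$.
\end{proof}

\subsection{The size of the shift}

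Identify the red classes with $\Z/J$. By Lemma~\ref{L:run}(1), the bijection $\tau^{-1}$ is a translation on each of the two runs, so it is the rotation by $-N_+$. It is conjugate to $\sigma^{-1}$, so $N_+$ is prime to $J\ge4$. Therefore the smaller of $N_\pm$, which we call $N$, is at most $f<n$. Let $\theta$ be the corresponding $\theta_\pm$, and put
\[ \ell=n-N\ge1,\qquad \ep=N-\bar n\le\ell . \]

\begin{lemma}\label{L:theta}
If $N=N_+$ then $\theta>3$, and if $N=N_-$ then $\theta>1+\kappa$. If $\ep\ge1$, then
\begin{enumerate}
\item $\theta>3$ and $\ep\le1+\omega\sqrt\theta$, and
\item at least one of $\theta>4$, $\ \ep=1$, $\ \kappa>3$ holds.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{L:area} and Cauchy--Schwarz,
\begin{equation}\label{E:CS}
(i-1)^2\le D(x_i-u)\qquad(1\le i\le a).
\end{equation}

\emph{The case $N=N_-$.} Here $\theta=x_{N+1}/(u-1)>u/(u-1)>1+\kappa$. Suppose that $\ep\ge1$. Since $N_+=a+1-\ep$, equation \eqref{E:shift} gives $D=1+\theta_+x_\ep$. Hence
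\[ \theta=D\bar D/\theta_+>\bar Dx_\ep\ge\bar Du+(\ep-1)^2/\kappa . \]
By Lemma~\ref{L:run}(3), $4\le E=\kappa(\bar D-1)<(\bar D-1)^2$. So $\bar D>3$, and $\bar Du=\bar D+(\bar D-1)/\kappa>4$. Both (1) and (2) follow.

\emph{The case $N=N_+$.} The element $h$ takes $(U_{N+1},U_N)$ to $(U_1,V)\sim\bar c$, so $N$ is not self-paired. By Lemmas~\ref{L:descent} and \ref{L:run}(3), $4\le x_N=1+\theta\xi_0$. Thus $\theta>3$, and there is nothing more to prove unless $\ep\ge2$.

In that case $h$ takes $(B,U_\ep)$ to dart number $-\bar n$. This is the first dart of a copy of the second run, whose base has width $1/\bar D$. Lemma~\ref{L:area} for that run shows that $(U_\ep,U_{\ep-1})\sim c$, so $\ep-1$ is self-paired. It also gives
\[ x_\ep=1+\theta\bar u/\bar D,\qquad x_{\ep-1}=1+\theta(1-1/\bar D)/\bar D . \]
Write $r=r_{\ep-1}$. By \eqref{E:u},
\[ r=\theta\kappa/\bar D,\qquad x_\ep=1+ru,\qquad x_{\ep-1}-u=(r-1)(u-1). \]
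So $r\ge1$, and $x_\ep\ge4$ by Lemma~\ref{L:run}(3). Since $D(u-1)=\bar D-1$, inequality \eqref{E:CS} gives
\[ (\ep-2)^2\le(r-1)(\bar D-1)\le\big(\sqrt{r\bar D}-1\big)^2=\big(\omega\sqrt\theta-1\big)^2, \]
which proves (1). Finally $\ep+N\le n$, so $D>x_{\ep+N}>\theta x_\ep$. This says that $\kappa^2>rx_\ep$. Multiplying by $u<1+1/\kappa$ gives $\kappa^2+\kappa>(x_\ep-1)x_\ep\ge12$, so $\kappa>3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:nolong} when there is one blue edge]
By \eqref{E:shift}, $r_{j+N}=\theta r_j$ for $1\le j\le\ell$. Let the residue classes modulo $N$ in $\{1,\dots,n\}$ have sizes $q_1+1,\dots,q_N+1$, so that $\sum q_i=\ell$. The first and last members of class $i$ contribute at least $2\cosh(\frac12q_i\log\theta)-2$ to $\Delta$. Therefore
\[ \Delta\ge C\sum q_i^2,\qquad\text{where }C=\sqrt\theta+1/\sqrt\theta-2 . \]
Note that $C>0.3$ if $\theta>3$, and $C>1/2$ if $\theta>4$. Since $\bar n=N-\ep$ and $n-\bar n=\ell+\ep$, Lemma~\ref{L:F} gives
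\begin{equation}\label{E:final}
\sum_{i=1}^N\big(Cq_i^2-\eta q_i+\eta^2\big)<\ep\eta+\ep\eta^2-H\eta^2 .
\end{equation}

Suppose that $\ep\le0$, so that the right side is negative. If $\theta>3$, every term on the left is nonnegative, a contradiction. Otherwise $1+\omega^2<\theta\le3$ by Lemma~\ref{L:theta}, so $\eta<1/2$ and $C\ge(\omega^2+2)/\sqrt{\omega^2+1}-2$. This function of $\omega$ exceeds $0.12$ at $1$, and its derivative exceeds $0.35$ for $\omega\ge1$. Thus $C\ge0.12+0.35\eta\ge\eta-\eta^2$. Each term on the left is then at least $\eta(q_i-1)(q_i-\eta(q_i+1))\ge0$, again a contradiction.

Suppose that $\ep\ge1$. The left side of \eqref{E:final} is at least $(C-\frac14)\sum q_i^2\ge(C-\frac14)\ep$, so
\begin{equation}\label{E:final2}
0.05<C-\tfrac14<\eta-\eta^2(H/\ep-1).
\end{equation}
By Lemma~\ref{L:theta}, one of the following four cases occurs.
\begin{itemize}
\item $\ep=1$. The right side of \eqref{E:final2} is at most $\eta-7\eta^2\le1/28$, which is too small.
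\item $\theta\le4$ and $\kappa>3$. Then $\eta>0.7$ and $H/\ep\ge H/(1+2\omega)>2.5$, so the right side of \eqref{E:final2} is negative.
\item $\theta>4$ and $H\ge2\ep$. The right side of \eqref{E:final2} is at most $\eta-\eta^2\le\frac14<C-\frac14$.
\item $H<2\ep$. Then $2\omega\sqrt\theta>\omega^2+2\omega+3$, so $\sqrt\theta>1+\sqrt3$ and $C>0.4\sqrt\theta>1$. As $H>6\omega$, we get $CH>2\omega\sqrt\theta>\ep$, and hence $C(\bar n+H)>N$. Therefore
\[ \Delta+\eta^2(\bar n+H)\ge C\ell^2/N+\eta^2(\bar n+H)>2\eta\ell\ge\eta(n-\bar n), \]
contrary to Lemma~\ref{L:F}.
\end{itemize}
Each case is impossible. This completes the proofs of Theorems~\ref{T:nolong} and \ref{T:main}.
\end{proof}

\section{Counting the 3--manifolds}\label{S:count}

We now drop assumption \eqref{E:assume} and prove Theorem~\ref{T:count}.

\begin{lemma}\label{L:lengths}
The lengths of the runs of a fully punctured pseudo-Anosov satisfy
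\[ \prod_{\rm runs}2a\le\La^2(2+4\log\La)^{2m}. \]
\end{lemma}

\begin{proof}
Fix a run. For $j\le n$, Lemma~\ref{L:tet}(3) shows that $\bar p_{j+1}$ is wider than its predecessor by the factor $x_{j+1}/(x_{j+1}-1)\ge e^{1/E}$. These $n$ darts are inequivalent, so $e^{n/E}\le\La^2$ by \eqref{E:periods}. Thus $a\le E(1+2\log\La)$. Now multiply over the runs.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{T:count}]
The mapping torus is determined by the finite set of classes of darts, together with the colors, the predecessor map and reversal. Indeed, tetrahedra correspond to pairs $\{p,\bar p\}$. Label each face by its widest edge, oriented to have the face on its left. By Lemma~\ref{L:tet}, the tetrahedron $\{p,\bar p\}$ has faces labeled $p$ and $\bar p$. Its other two faces are labeled by the predecessors of $p$ and $\bar p$ if these are blue, and by their reverses if they are red. The labels also distinguish the three vertices of each face, so they determine the gluings.

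Call a number \emph{moderate} if it is at most $\exp(O(\log P\log\log P))$. For elements of $\Psi_P^\circ$ we have $\La\le P^3$, and $m=O(\log P)$ by Theorem~\ref{T:toggle}. So $(2m)^{O(m)}$ is moderate. By Lemma~\ref{L:lengths}, there is a moderate number $Z=Z(P)$ with $\prod2a\le Z$. Fix $m$. We specify the data in three stages.

First choose the lengths and colors of the $2m$ runs, and the permutation that takes each run to the next. The number of lists of $2m$ positive integers with product at most $Z$ is at most
\[ \sum_{a_1,\dots,a_{2m}\ge1}\Big(\frac{Z}{a_1\cdots a_{2m}}\Big)^2=Z^2\zeta(2)^{2m}. \]
So there is a moderate number of choices. They determine the colors, the predecessor map and $\sigma$. Each cycle of $\sigma$ is a union of runs. Hence there are at most $2m$ cycles, and the product of their lengths is at most $Z$.

Next choose $\tau$. By Lemma~\ref{L:run}(1), $\tau^{-1}$ takes each run, in order, to an interval in a cycle of $\sigma$. These $2m$ intervals partition the cycles. So $\tau$ is determined by their cyclic arrangement in each cycle and by the position of one interval in each cycle. There are at most $(2m)^{O(m)}Z$ choices.

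Finally, reversal conjugates $\sigma$ to $\tau$. It is determined by a matching of their cycles and by its value at one point of each cycle. There are at most $(2m)!\,Z$ choices. The total, summed over $m$, is moderate.
\end{proof}

For the lower bound we count covers, following the method of Burger--Gelander--Lubotzky--Mozes \cite{BGLM}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{T:count}]
Choose a nonarithmetic hyperbolic once-punctured torus bundle $\mathbb H^3/\Gamma_0$; these exist by \cite{BMR}. Let $\lambda_0$ be the dilatation of its monodromy. By Margulis's theorem \cite{Ma}, $\Gamma_0$ has finite index $e_0$ in its commensurator $G<\operatorname{Isom}(\mathbb H^3)$. By Cooper--Long--Reid \cite{CLR}, the group of a cusped hyperbolic $3$--manifold of finite volume has a subgroup of finite index that maps onto a free group of rank two. Let $e_1$ be such an index for $\Gamma_0$.

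The free group of rank two has at least $k!$ subgroups of index $k$, as one sees by letting one generator act as a $k$--cycle. So $\Gamma_0$ has at least $k!$ subgroups of index $e_1k$. By Mostow--Prasad rigidity, two of them give homeomorphic covers only if they are conjugate in $G$. Each has at most $e_0e_1k$ conjugates in $G$. We obtain at least $(k-1)!/(e_0e_1)$ distinct manifolds.

Each cover is the mapping torus of a fully punctured map with dilatation $\lambda_0^j$ on a surface with $|\chi|=e_1k/j$, for some $j$. Its normalized dilatation is thus $\lambda_0^{e_1k}$. Take $k=\lfloor\log P/(e_1\log\lambda_0)\rfloor$ and apply Stirling's formula.
\end{proof}

\end{document}
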